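\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\G}{\mathbb G}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathfrak M}
\newcommand{\N}{\mathcal N}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\title[The TOG-Principle for non-trapping surfaces]{The Transport Oka-Grauert Principle for non-trapping surfaces}
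\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bohr and Paternain proved that the transport twistor space of a simple surface carries only trivial holomorphic vector bundles. We determine all compact surfaces with strictly convex boundary for which this is true: they are the non-trapping surfaces without conjugate points in the interior. On every non-trapping surface the principle holds approximately, in that the attenuations with a holomorphic integrating factor are dense.

The proofs rest on a unique continuation theorem, obtained from the Pestov identity with a weight that is constant along geodesics. It also shows that the geodesic, attenuated and non-Abelian X-ray transforms are injective up to gauge on all smooth non-trapping surfaces with strictly convex boundary, and that the geodesic X-ray transform is locally injective near a strictly convex boundary point.
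\end{abstract}

\maketitle

\section{Introduction}

Transport equations along the geodesic flow lie behind many inverse problems on Riemannian surfaces, and the strongest results about them use complex analysis in the velocity variable. Bohr and Paternain \cite{BP} gave this a geometric form. They attached to a surface a degenerate complex surface $Z$, its twistor space, and proved that all holomorphic vector bundles on $Z$ are trivial if the surface is simple. Our aim is to find the exact range of this principle and to see what is left of it outside that range. The method also settles the injectivity problem for X-ray transforms on non-trapping surfaces.

Let us fix the setting. Unless stated otherwise, $(M,g)$ is a smooth, compact, connected, oriented surface with non-empty, strictly convex boundary. We write $X$ for the geodesic vector field on the unit tangent bundle $SM$, and $\partial_\pm SM$ for the inward and outward pointing parts of $\partial SM$. The surface is \emph{non-trapping} if every geodesic leaves it in finite time, and \emph{simple} if in addition it has no conjugate points. We say that it has \emph{no conjugate points in the interior} if no geodesic segment contained in $M^\circ$ has conjugate endpoints.

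\subsection{Holomorphic integrating factors}
Expand functions on $SM$ into vertical Fourier modes, $u=\sum_k u_k$, and call $u$ \emph{fibrewise holomorphic} if $u_k=0$ for $k<0$. For fixed $n\ge1$ put
\begin{align*}
\mho&=\{\A\in C^\infty(SM,\C^{n\times n}):\A_k=0\text{ for }k<-1\},\\
\G&=\{F\in C^\infty(SM,GL(n,\C)):F,\,F^{-1}\text{ fibrewise holomorphic}\}.
\end{align*}
A \emph{holomorphic integrating factor} for the attenuation $\A\in\mho$ is a solution $F\in\G$ of $(X+\A)F=0$. Let $\mho_0\subset\mho$ be the set of attenuations that have one. The main theorem of \cite{BP} states that $\mho_0=\mho$ on simple surfaces. We prove:

\begin{theorem}\label{main}
Let $(M,g)$ have strictly convex boundary and let $n\ge1$.
\begin{enumerate}
\item $\mho_0$ is $C^\infty$-dense in $\mho$ if and only if $M$ is non-trapping.
\item $\mho_0=\mho$ if and only if $M$ is non-trapping and has no conjugate points in the interior.
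\end{enumerate}
\end{theorem}

The condition in (ii) is strictly weaker than simplicity. Consider the non-trapping metrics $(1+\kappa r^2)^2dr^2+r^2d\theta^2$, $\kappa>0$, on the disk of radius $R$. By Monard and Qi \cite{MQ} they are simple exactly when $\kappa R^2<1$. Applying this to concentric disks, we see that $\mho_0=\mho$ exactly when $\kappa R^2\le1$.

The proof starts from the linearised problem, a transport equation within spaces of fibrewise holomorphic functions. We show that its transpose is injective on every non-trapping surface, and satisfies an a priori estimate if there are no conjugate points in the interior. To return to the nonlinear problem we integrate an ODE along a path of attenuations, as in Moser's homotopy method \cite{Mos}. This takes the place of the Nash-Moser theorem in \cite{BP}. Part (i) needs, in addition, a Runge theorem and Grauert's bumping method (cf.\ \cite{HL}).

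\subsection{Twistor correspondence}
The twistor space $Z$ is the closed unit disk bundle of $M$, with the degenerate complex structure of \cite[\S4]{BP}. Let $\M_n(Z)$ be the moduli space of (topologically trivial) holomorphic bundles of rank $n$ on $Z$, smooth up to the boundary. The group $\G$ acts on $\mho$ by $\A\triangleleft F=F^{-1}XF+F^{-1}\A F$, and $\mho_0$ is the orbit of $0$. By \cite[Proposition 4.12]{BP} there is an injection $\mho/\G\to\M_n(Z)$, which is bijective if $M$ is a disk. Non-trapping surfaces are disks, so Theorem \ref{main} gives:

\begin{theorem}[Sharp Transport Oka-Grauert principle]\label{tog}
Let $(M,g)$ have strictly convex boundary and let $n\ge1$. Then $\M_n(Z)=0$ if and only if $M$ is non-trapping and has no conjugate points in the interior. On all other non-trapping surfaces the trivial bundle is a dense point of $\M_n(Z)\cong\mho/\G$, but not the only point.
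\end{theorem}

\subsection{X-ray transforms}
A function on $SM$ has \emph{degree $\le m$} if its modes vanish for $|k|>m$. A \emph{pair} is an attenuation of degree $\le 1$, that is, $\A(x,v)=A_x(v)+\Phi(x)$ with a complex matrix valued $1$-form $A$ and matrix field $\Phi$. On a non-trapping surface the attenuated and non-Abelian X-ray transforms are $I_\A f=u|_{\partial_+SM}$ and $C_\A=R|_{\partial_+SM}$, where
\[
(X+\A)u=-f,\quad u|_{\partial_-SM}=0,\qquad\qquad (X+\A)R=0,\quad R|_{\partial_-SM}=\Id .
\]

\begin{theorem}\label{inj}
Let $(M,g)$ be non-trapping with strictly convex boundary, and let $\A,\B$ be pairs.
\begin{enumerate}
\item If $f\in C^\infty(SM,\C^n)$ has degree $\le m$ and $I_\A f=0$, then $f=(X+\A)u$ for a smooth $u$ of degree $\le m-1$ with $u|_{\partial SM}=0$. If $m=0$, then $f=0$.
\item If $C_\A=C_\B$, then $\B=\A\triangleleft\varphi$ for some $\varphi\in C^\infty(M,GL(n,\C))$ with $\varphi|_{\partial M}=\Id$.
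\end{enumerate}
\end{theorem}

For $\A=0$, part (i) says that the geodesic X-ray transform is injective on functions and solenoidal injective on symmetric tensors of every order. There is also a local statement.

\begin{theorem}\label{local}
Let $M$ be any smooth Riemannian surface whose boundary is strictly convex at $p$, and let $O$ be a neighbourhood of $p$. If $f\in C(M)$ integrates to zero over all geodesic segments in $O$ with endpoints on $\partial M$, then $f=0$ near $p$.
\end{theorem}

\subsection{Discussion of related work}
Before \cite{BP}, holomorphic integrating factors were constructed in the scalar case on simple surfaces \cite{SaU} and, with less regularity, in the Euclidean matrix case \cite{ER}. Later work on twistor spaces includes the blow-down maps of \cite{BMP,MQ}; those of \cite{MQ} exist also in cases where Theorem \ref{tog} produces nontrivial bundles. The obstruction in Theorem \ref{main}(ii) is a version of the cancellation of singularities found by Monard, Stefanov and Uhlmann \cite{MSU}. Their paper leaves aside conjugate points on the boundary, which we treat in \S\ref{s_reg}.

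On simple surfaces Theorem \ref{inj} goes back to Mukhometov for functions and to \cite{SaU,PSU13,PSU12,PS} in the other cases; see \cite{PSU23}. With conjugate points, injectivity was known for rotationally symmetric metrics, for piecewise constant functions and for analytic metrics. To our knowledge the smooth case was open even for functions; see \cite{MQ,MST,JR}. Theorem \ref{local} was known in the plane \cite{Str} and for analytic metrics \cite{Kri,MST}, and it fails for general smooth weights \cite{Bom}. In dimensions $\ge3$ the local theorem is due to Uhlmann and Vasy \cite{UV}. We follow them and \cite{PSUZ} in passing from local to global results with a convex function.

The new ingredient is the weight in \S\ref{s_ucp}. Conjugating the Pestov identity by a scalar holomorphic integrating factor is an idea from \cite{PSU12}. We use a factor whose modulus is constant along geodesics, equal to $1$ on one side of a convex curve and exponentially large on some geodesics on the other side. It plays the role of the plurisubharmonic weights in H\"ormander's approach to Runge approximation \cite{H65}. The Carleman estimates of \cite{PS2} are different, as their weights depend on the Fourier degree. We do not treat non-convex boundaries, and we obtain no stability estimates in Theorems \ref{inj} and \ref{local}.

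\section{Preliminaries}\label{prelim}

Background for this section can be found in \cite{PSU23}. Let $\varphi_t$ be the geodesic flow, $V$ the vertical vector field, $X_\perp=[X,V]$ and $K$ the Gaussian curvature. Then $[V,X_\perp]=X$ and $[X,X_\perp]=-KV$. We have $Vu_k=iku_k$ and $X=\eta_++\eta_-$, where $\eta_\pm=(X\pm iX_\perp)/2$ shifts modes by $\pm1$. Over a disk, $\theta$ denotes the angle in isothermal coordinates. The function $X\theta$ is real and has only the modes $\pm1$.

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ product and norm, and $\|\cdot\|_s$ for Sobolev norms. Norms of compactly supported distributions are taken in a closed ambient manifold. A distribution \emph{vanishes over} $U$ if it vanishes on $SU$, and \emph{supported over} is used in the same way.

Let $\Pi_m$ be the projection onto the modes $k\ge m$ and $\Omega_{\ge m}(M)=\Pi_mC^\infty(SM)$, with scalar, vector or matrix values. The projection acts fibre by fibre and is bounded on all Sobolev spaces. Composing it with Seeley's operator, we can extend elements of $\Omega_{\ge m}(M)$ continuously and linearly to a larger surface. If $b$ has no modes above $0$ and $\A\in\mho$, then
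\begin{equation}\label{triangular}
\Pi_m b=\Pi_m b\,\Pi_m,\qquad \Pi_m(X-\A^*)=\Pi_m(X-\A^*)\Pi_{m-1}.
\end{equation}
The dual of $\Omega_{\ge m}(M)$ consists of the distributions $u=\Pi_mu$ supported over $M$. The transpose of $X+\A:\Omega_{\ge m}\to\Omega_{\ge m-1}$ is $-\Pi_m(X-\A^*)$.

\subsection{Convexity and factorisation}
A function $\phi$ is \emph{strictly convex} if $X^2\phi>0$. We use the following theorem of Betel\'u, Gulliver and Littman \cite{BGL}, in the form of \cite[Lemma 2.2]{PSUZ}: \emph{a compact surface with strictly convex boundary is non-trapping if and only if it has a smooth strictly convex function.}

For non-trapping $M$ we fix a slightly larger non-trapping surface $M_1$ with strictly convex boundary, such that geodesics leaving $M$ do not return. If an attenuation is extended with compact support in $SM_1^\circ$, then the solution of $(X+\A)R=0$ with $R=\Id$ on $\partial_+SM_1$ is smooth and depends continuously on $\A$. The next lemma is \cite[Lemma 5.2]{PS} with a parameter.

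\begin{lemma}\label{fac}
If $M$ is non-trapping and $\A(t)$ is a continuous path in $\mho$, there is a continuous path $G(t)$ in $\G$ such that each $\A(t)\triangleleft G(t)$ is a pair.
\end{lemma}

\begin{proof}
Take $R(t)$ as above and factor it on each fibre as $R=GU$, with $G\in\G$ and $U$ unitary, $U=\Id$ at $\theta=0$. This factorisation is a diffeomorphism of loop groups \cite[Theorem 8.1.1]{PrS}, so $G$ is smooth on $SM$ and continuous in $t$. Now $\A\triangleleft G=-(XU)U^{-1}$ lies in $\mho$ and is skew-Hermitian, hence it has degree $\le1$.
\end{proof}

\subsection{The Pestov identity}
We need a special case of the identity in \cite{PSU12}. Since the sign of the last term matters, we include the proof.

\begin{lemma}\label{pestov}
Let $\lambda\in C^\infty(M,\R)$ and $P=X-i(X_\perp\lambda)$. For $z\in C_c^\infty(SM^\circ)$,
\[
\sum_k(k^2-1)\|(Pz)_k\|^2=\|PVz\|^2-(KVz,Vz)+\sum_k k\,\big((\Delta\lambda)z_k,z_k\big).
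\]
\end{lemma}

\begin{proof}
Put $Q=[P,V]=X_\perp+i(X\lambda)$. The structure equations give $[V,Q]=P$ and $[P,Q]=-KV+i\Delta\lambda$, where $\Delta\lambda=X^2\lambda+X_\perp^2\lambda$. Therefore
\[
PV^2P-VP^2V=QVP-VPQ=-V[P,Q]-P^2.
\]
As $P$ and $V$ are skew-adjoint, this yields $\|VPz\|^2-\|PVz\|^2=([P,Q]z,Vz)+\|Pz\|^2$, which is the claim.
\end{proof}

\section{Unique continuation}\label{s_ucp}

All our results depend on the following theorem.

\begin{theorem}\label{ucp}
Let $U$ be an oriented Riemannian surface without boundary, $p\in U$, and $\phi$ a strictly convex function with $\phi(p)=0$ and $d\phi(p)\ne0$. Let $\A$ be a smooth attenuation on $SU$ with no modes below $-1$, and let $m\in\Z$. Suppose that $u\in\mathcal D'(SU,\C^n)$ satisfies
\[
u=\Pi_{m-1}u,\qquad \Pi_m(X-\A^*)u=0,\qquad u=0\text{ over }\{\phi>0\}.
\]
Then $u=0$ over a neighbourhood of $p$.
\end{theorem}

Two lemmas prepare the proof. Call a closed geodesic disk $B$ \emph{small} if it is simple and its geodesics have length at most $\pi(1+\sup_B|K|)^{-1/2}$. The first lemma constructs the weight.

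\begin{lemma}\label{weight}
For $p$ and $\phi$ as above there are a small disk $B$ centred at $p$ and $\epsilon_0>0$ with the following property. For $0<\epsilon<\epsilon_0$ there is $h\in C^\infty(SB)$ with $h\ge0$, $h(x,-v)=h(x,v)$ and
\[
Xh=0,\qquad \Delta h_0\ge0,\qquad h=0\text{ over }\{\phi\le-\epsilon\},\qquad h_0>0\text{ on }\{\phi>-\epsilon\}.
\]
\end{lemma}

\begin{proof}
Fix a simple disk $B'$ centred at $p$. Let $\ell(x,v)$ be the minimum of $\phi$ on the maximal geodesic in $B'$ through $(x,v)$. This function is continuous, even in $v$ and invariant under the flow. For $x$ in the interior of $B'$ we have $\ell(x,v)\le\phi(x)$, with equality exactly when $d\phi(v)=0$.

Let $\pm v_0$ be the unit vectors in $\ker d\phi(p)$. Since $X^2\phi>0$, the implicit function theorem shows that $\ell$ is smooth near $(p,\pm v_0)$. At these two points $\phi-\ell$ has a minimum, so $d\ell=d\phi\neq0$ there. Let $\nabla_x,\Delta_x$ be the Euclidean operators in isothermal coordinates, taken at fixed $\theta$. Choose an open neighbourhood $\mathcal U$ of $(p,\pm v_0)$ on which
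\[
|\nabla_x\ell|^2\ge c>0,\qquad|\Delta_x\ell|\le C,\qquad|\ell|<\delta,
\]
where $\delta$ is so small that $c(r^{-2}-2r^{-1})\ge C$ for $0<r<2\delta$. As $\ell(p,v)<0$ for $v\ne\pm v_0$, there are a small disk $B\subset B'$ and $\epsilon_0\in(0,\delta)$ with $\ell<-\epsilon_0$ on $SB\setminus\mathcal U$.

Put $h=\psi(\ell+\epsilon)$, where $\psi(r)=e^{-1/r}$ for $r>0$ and $\psi(r)=0$ otherwise. Then $h$ is smooth on $SB$. Where $r=\ell+\epsilon>0$ we have
\[
\Delta_xh=\psi'(r)\big[(r^{-2}-2r^{-1})|\nabla_x\ell|^2+\Delta_x\ell\big]\ge0 .
\]
Averaging over $\theta$ gives $\Delta h_0\ge0$. The last two properties follow from $\max_v\ell(x,v)=\phi(x)$.
\end{proof}

Given such an $h$, put $w=h_0+2\sum_{k>0}h_k$. This is fibrewise holomorphic and $\re w=h$. Since $h$ has only even modes and $Xh=0$, we find $Xw=\eta_-h_0-\eta_+h_0=-iX_\perp h_0$, a form of the commutator formula of \cite{PU}. Hence, for $\tau\ge1$,
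\begin{equation}\label{Ptau}
P_\tau:=X-i\tau(X_\perp h_0)=e^{\tau\bar w}Xe^{-\tau\bar w}=e^{-\tau w}Xe^{\tau w}=e^{-i\tau\im w}Xe^{i\tau\im w}.
\end{equation}

\begin{lemma}\label{carleman}
Let $z=\Pi_1z$ be supported over a compact set $B_1\subset B^\circ$, and let $q=\Pi_2P_\tau z$.
\begin{enumerate}
\item If $z\in H^2$, then $\|z\|\le\|Vz\|\le\|Vq\|$.
\item If $s\ge0$ is an integer and $z\in H^{1-s}$, then $\|z\|_{-s-1}\le C\tau^N\|q\|_{-s}$, with $C$ and $N$ independent of $z$ and $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we may assume that $z$ is smooth. The last expression in \eqref{Ptau} and Wirtinger's inequality along geodesics give $\|P_\tau Vz\|^2\ge(1+\sup_B|K|)\|Vz\|^2$. Apply Lemma \ref{pestov} with $\lambda=\tau h_0$. The last term there is non-negative, because $\Delta h_0\ge0$ and $z_k=0$ for $k\le0$. The left hand side is at most $\|Vq\|^2$, because $P_\tau z$ has no negative modes. This proves (i).

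For (ii) we write $\lesssim$ for inequalities that hold up to a factor $C\tau^N$. We have $P_\tau z=q+f$, where $f$ has only the modes $0$ and $1$. Let
\[
G_\pm b=e^{-i\tau\im w}\int_{\pm t>0}(e^{i\tau\im w}b)\circ\varphi_t\,dt,
\]
the integral being taken along the orbit in $SB$. Between cut-offs supported over $B^\circ$, these operators have norm $\lesssim1$ on every Sobolev space. Since $z$ has compact support, $z=G_-(q+f)=-G_+(q+f)$. With $S=(\Pi_0-\Pi_2)(G_++G_-)$ it follows that $Sf=-Sq$.

Identify $f$ with the $\C^2$-valued distribution $(f_0,e^{-i\theta}f_1)$ on $B^\circ$. On such distributions $S$ is the normal operator of the X-ray transform with weight $e^{i\tau\im w}(1,e^{i\theta})$. As $B$ is simple, this is a classical pseudodifferential operator of order $-1$ (cf.\ \cite[\S4.2]{AA}). Its principal symbol is a positive multiple of
\[
|\xi|^{-1}\sum_{v\perp\xi}\begin{pmatrix}1&e^{i\theta}\\e^{-i\theta}&1\end{pmatrix}=2|\xi|^{-1}\Id,
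\]
which does not depend on $\tau$. Each seminorm of its full symbol is controlled by finitely many derivatives of the weight, so it is $\lesssim1$.

Take $\chi\in C_c^\infty(B^\circ)$ equal to $1$ near $B_1$, and an operator $\Lambda$ with the inverse principal symbol. Then $R=\chi^2-\chi\Lambda\chi S$ has order $-1$, and $f=-\chi\Lambda\chi Sq+Rf$. Iterating this identity, we get $f=f'+f''$, both terms supported over $\supp\chi$, with $f''=R^{s+5}f$ and
\[
\|f'\|_{-s-1}\lesssim\|q\|_{-s},\qquad\|f''\|_3\lesssim\|f\|_{-s-2}\lesssim\|z\|_{-s-1}.
\]
Thus $z=z'+z''$, where $z'=\chi\Pi_1G_-(q+f')$ and $z''=\chi\Pi_1G_-f''$ satisfy $\|z'\|_{-s-1}\lesssim\|q\|_{-s}$ and $\|z''\|_3\lesssim\|z\|_{-s-1}$. For $q''=\Pi_2P_\tau z''=q-\Pi_2P_\tau z'$ we obtain
\[
\|q''\|_2\lesssim\|z\|_{-s-1},\qquad\|q''\|_{-s-2}\lesssim\|q\|_{-s}.
\]
Interpolate to bound $\|q''\|_1$ and apply (i) to $z''$. With $\vartheta=1/(s+4)$ the result is
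\[
\|z\|_{-s-1}\lesssim\|q\|_{-s}+\|q\|_{-s}^{\vartheta}\|z\|_{-s-1}^{1-\vartheta},
\]
and Young's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ucp}]
\emph{Step 1: Reductions.} We may shrink $U$. Replacing $u$ by $e^{i(2-m)\theta}u$ and $\A$ by $\A+i(m-2)X\theta$, we may assume that $m=2$. By \cite[Theorem 1.3]{BP}, $\A$ has a holomorphic integrating factor $F$ on a simple disk around $p$. Then $X(F^*u)=F^*(X-\A^*)u$. By \eqref{triangular}, $u'=\Pi_1(F^*u)$ satisfies $\Pi_2Xu'=0$ and $u=\Pi_1((F^*)^{-1}u')$. So we may assume that $\A=0$ and $n=1$.

After subtracting $\delta\,d(p,\cdot)^2$ from $\phi$, with $\delta>0$ small, $u$ is supported over $\{\phi\le-\delta\,d(p,\cdot)^2\}$. Take $B$ and $\epsilon_0$ from Lemma \ref{weight}, and multiply $u$ by a function in $C_c^\infty(B^\circ)$ that equals $1$ near $p$. Now $u$ has compact support, and $q=\Pi_2Xu$ is supported over $\{\phi\le-2\epsilon\}$ for some $\epsilon\in(0,\epsilon_0)$. Let $h$ and $w$ correspond to this $\epsilon$.

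\emph{Step 2: A polynomial bound.} Put $u^\tau=\Pi_1(e^{\tau\bar w}u)$. The functions $e^{\pm\tau\bar w}$ have no positive modes and equal $1$ near the support of $q$. So \eqref{triangular} and \eqref{Ptau} give
\begin{equation}\label{utau}
\Pi_2P_\tau u^\tau=\Pi_2(e^{\tau\bar w}q)=q,\qquad u=\Pi_1(e^{-\tau\bar w}u^\tau).
\end{equation}
By Lemma \ref{carleman}, $\|u^\tau\|_{-s-1}\le C\tau^N$ for some $s$ and $N$. (If $u$ is smooth, part (i) of the lemma is enough.)

\emph{Step 3: Test functions.} Let $D=B\cap\{\phi\le-\epsilon/2\}$, and let $\alpha=\Pi_1\alpha$ be smooth and compactly supported over $B^\circ\setminus D$. It suffices to show that $(u,\alpha)=0$. Let $\Gamma_+$ and $\Gamma_-$ be the sets of points in $\supp\alpha$ whose forward, respectively backward, orbit in $SB$ meets $SD$. These sets are compact, and they are disjoint because $\phi$ is convex. Choose a smooth $\chi$ with $\chi=0$ on $\Gamma_+$ and $\chi=1$ on $\Gamma_-$, and put
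\[
\beta=\int_{t<0}(\chi\alpha)\circ\varphi_t\,dt-\int_{t>0}((1-\chi)\alpha)\circ\varphi_t\,dt .
\]
Then $\beta\in C^\infty(SB)$, $X\beta=\alpha$, and $\beta=0$ over $D$. By \eqref{utau} and \eqref{Ptau},
\begin{equation}\label{pairing}
(u,\alpha)=\big(u^\tau,P_\tau(e^{-\tau w}\beta)\big)=-(q,e^{-\tau w}\beta)+\big(u^\tau,P_\tau(1-\Pi_2)(e^{-\tau w}\beta)\big).
\end{equation}
The first term on the right is zero, since $q$ and $\beta$ have disjoint supports.

\emph{Step 4: Decay.} On $B\cap\{\phi\ge-\epsilon/2\}$ we have $h_0\ge3c$ for some $c>0$. Extend $w(x,\cdot)$ holomorphically to the unit disk. As $h\ge0$, Harnack's inequality gives $\re w\ge c$ on the circle of radius $1/2$. Write $e^{-\tau w}=\sum_{j\ge0}a_j(x)e^{ij\theta}$. Cauchy's formula on the circles of radius $1$ and $1/2$ yields
\[
|\partial_x^\gamma a_j|\le C_\gamma\tau^{|\gamma|}\min(1,2^je^{-c\tau})\quad\text{on }B\cap\{\phi\ge-\epsilon/2\}.
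\]
The $k$th mode of $e^{-\tau w}\beta$ is $\sum_ja_je^{ij\theta}\beta_{k-j}$. Let $k\le1$. The terms with $j\le c\tau$ contain an exponentially small factor. In the other terms $|k-j|\ge c\tau+|k|-2$, and the modes of $\beta$ decay rapidly with all derivatives. Hence $(1-\Pi_2)(e^{-\tau w}\beta)=O(\tau^{-\infty})$ in $C^\infty(SB)$. By Step 2, the last term in \eqref{pairing} tends to zero as $\tau\to\infty$.
\end{proof}

\begin{corollary}[Support theorem]\label{support}
Let $U$, $\A$ and $m$ be as in Theorem \ref{ucp}, let $\phi$ be any strictly convex function on $U$, and let $u=\Pi_{m-1}u$ have compact support. If $\Pi_m(X-\A^*)u$ is supported over $\{\phi\le c\}$, then so is $u$. In particular, $\Pi_m(X-\A^*)u=0$ implies $u=0$.
\end{corollary}

\begin{proof}
Suppose that the maximum of $\phi$ on the projection of $\supp u$ exceeds $c$ and is attained at $p$. If $d\phi(p)\ne0$, this contradicts Theorem \ref{ucp} near $p$. If $d\phi(p)=0$, then $p$ is a strict local minimum of $\phi$, hence an isolated point of the projection. Then Theorem \ref{ucp} applies with any strictly convex function near $p$ that vanishes at $p$ and has non-zero differential.
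\end{proof}

\section{Matrix holomorphic integrating factors}

In this section we prove Theorem \ref{main}(ii). Until \S\ref{s_obs} we assume:
\begin{equation}\label{H}\tag{H}
M\text{ is non-trapping and has no conjugate points in the interior.}
\end{equation}
We consider $C^1$ paths $\A:[0,1]\to\mho$ with $\A(0)=0$. Such a path is \emph{liftable} if there is a $C^1$ path $F(t)$ in $\G$ with $F(0)=\Id$ and $(X+\A(t))F(t)=0$. Applied to the path $t\A$, the next proposition shows that \eqref{H} implies $\mho_0=\mho$.

\begin{proposition}\label{lift}
Under \eqref{H}, every such path is liftable.
\end{proposition}

The proof takes three lemmas. The first is a regularity result, and it is where conjugate points on the boundary have to be dealt with.

\subsection{Regularity}\label{s_reg}
For $W\in C^\infty(SM_1,GL(N,\C))$ and a $\C^N$-valued distribution $f$ supported in $M$, let $I_Wf(\gamma)=\int W(\gamma,\dot\gamma)f(\gamma)\,dt$. This is a compactly supported distribution on the manifold of oriented geodesics of $M_1^\circ$.

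\begin{lemma}\label{reg}
Assume \eqref{H} and let $r\le s$. If $f\in H^r$ is supported in $M$ and $I_Wf\in H^{s+3}$, then $f\in H^s$ and
\[
\|f\|_s\le C\N,\qquad\N:=\|I_Wf\|_{s+3}+\|f\|_r .
\]
The constant is uniform for $W$ in compact subsets of $C^\infty(SM_1,GL(N,\C))$.
\end{lemma}

\begin{proof}
All constants below are controlled by finitely many derivatives of $W$ and $W^{-1}$, which gives the uniformity.

\emph{Step 1: Microlocal structure.} By \cite[\S3.2]{MSU}, $I_W$ is a Fourier integral operator of order $-1/2$ whose canonical relation is locally a canonical graph. On each branch it is elliptic, since $W$ is invertible. A non-zero covector at $\gamma$ determines a scalar Jacobi field along $\gamma$. It is related to exactly one conormal of $\gamma$ at each zero of this field, and to nothing else.

By Sturm's separation theorem, conjugate points move in the same direction along a geodesic. So under \eqref{H}, two conjugate points in $M$ are the two endpoints on $\partial M$ of their geodesic. Let $\Sigma$ be the set of non-zero conormals to such geodesics at their endpoints. It is a closed conic set over $\partial M$, and it does not meet $N^*\partial M$, by strict convexity. Each $\xi\in\Sigma$ has a partner $\xi'\in\Sigma$ at the other endpoint, related to the same covector. Applying microlocal parametrices to $I_Wf$, and using $\supp f\subset M$, we obtain:
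\begin{enumerate}[label=(\alph*)]
\item If $E$ is a pseudodifferential operator of order $0$ with microsupport disjoint from $\Sigma$, then $\|Ef\|_{s+2}\le C\N$.
\item If $\xi\in\Sigma$, then $\|Ef-Ff\|_{s+2}\le C\N$ for some $E$ that equals the identity microlocally near $\xi$ and some Fourier integral operator $F$ of order $0$. The latter is associated with the canonical transformation $\kappa$, defined near $\xi'$, that sends a conormal of a geodesic to the corresponding conormal at the conjugate point. Here $\kappa(\xi')=\xi$.
\end{enumerate}
If $M$ is simple, then $\Sigma=\emptyset$ and (a) proves the lemma.

Let $(y,\rho)$ be boundary normal coordinates, with $\rho>0$ inside $M$ and dual variables $(\xi_1,\xi_2)$. The function $\rho\circ\kappa$ vanishes at $\xi'$, and by \eqref{H} it is non-positive on $\{\rho=0\}$. So its differential at $\xi'$ is a multiple of $d\rho$. The multiple is negative: if one endpoint moves inwards along the geodesic, its conjugate point moves outwards with non-zero speed. Taylor's formula in $\rho$ gives, on a conic neighbourhood of $\xi'$,
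\begin{equation}\label{kappa}
\rho\circ\kappa=-c\rho-e,\qquad\text{with smooth functions }c>0,\ e\ge0 .
\end{equation}

\emph{Step 2: Frequency localisation.} By (a) we may cut $f$ off to a collar and regard it as a distribution on $\partial M\times\R$. Fix $R$ with $\Sigma\subset\{|\xi_2|<R|\xi_1|\}$. Let $\psi\in C_c^\infty(\{1/2<|\xi_1|<4\})$ equal $1$ for $1\le|\xi_1|\le2$, and let $\Sigma_0$ be the compact set $\Sigma\cap\{\xi_1\in\supp\psi\}$. Let $\tilde\psi\in C_c^\infty(\R\setminus0)$ equal $1$ on $\supp\psi$ and near the $\xi_1$-components of all partners of points in $\Sigma_0$. Choose $k\in C_c^\infty((0,1))$ with $\hat k(\xi_2)\ne0$ whenever $|\xi_2|\le R\max_{\supp\tilde\psi}|\xi_1|$. For $0<\hbar\le1$ put
\[
f_\hbar=\psi(\hbar D_y)\hat k(\hbar D_\rho)f,\qquad\tilde f_\hbar=\tilde\psi(\hbar D_y)\hat k(\hbar D_\rho)f .
\]
Both functions are smooth and supported in $\{0\le\rho\le C\}$, and $\|f_\hbar\|\le C\|\tilde f_\hbar\|$. Call a function \emph{negligible} if its $L^2$ norm is $O(\hbar^{s+2}\N)$. By (a), the parts of $f_\hbar$ and $\tilde f_\hbar$ with frequencies in $\{|\xi_2|\ge R|\xi_1|\}$ are negligible.

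\emph{Step 3: Concentration at the boundary.} We claim that
\begin{equation}\label{upper}
(\rho f_\hbar,f_\hbar)\le C\hbar\|\tilde f_\hbar\|^2+C\hbar^{2s+3}\N^2 .
\end{equation}
Let $\Op$ be the semiclassical Weyl quantisation. Take finitely many real symbols $a_j$, each supported in a small neighbourhood of a point of $\Sigma_0$, with $\sum a_j^2=1$ near $\Sigma_0$. By (a), $\Op(1-\sum a_j^2)f_\hbar$ is negligible. So, up to errors allowed in \eqref{upper}, the left hand side equals $\sum_j(\rho\Op(a_j)f_\hbar,\Op(a_j)f_\hbar)$.

The multiplier defining $\tilde f_\hbar$ is elliptic on $\kappa^{-1}(\supp a_j)$. By (b), $\Op(a_j)f_\hbar$ therefore equals $F_j\tilde f_\hbar$ up to a negligible term, where $F_j$ is a compactly microlocalised semiclassical Fourier integral operator of order $0$ associated with $\kappa$. Let $b\ge0$ be the matrix valued principal symbol of $F_j^*F_j$. Egorov's theorem and \eqref{kappa} give
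\[
(\rho F_j\tilde f_\hbar,F_j\tilde f_\hbar)=-(\Op(eb)\tilde f_\hbar,\tilde f_\hbar)-\re(\rho\Op(cb)\tilde f_\hbar,\tilde f_\hbar)+O(\hbar)\|\tilde f_\hbar\|^2 .
\]
By the sharp G\aa rding inequality for systems \cite[\S18.1]{Hor}, both $\Op(eb)$ and $\Op(cb)$ are $\ge-C\hbar$. The kernel $\mathsf k$ of $\Op(cb)$ is $O\big(\hbar^{-2}(1+|x-x'|/\hbar)^{-4}\big)$. Since $\tilde f_\hbar$ is supported in $\{\rho\ge0\}$, the difference
\[
\re(\rho\Op(cb)\tilde f_\hbar,\tilde f_\hbar)-(\Op(cb)\sqrt\rho\,\tilde f_\hbar,\sqrt\rho\,\tilde f_\hbar)
\]
is the quadratic form with kernel $\frac12(\sqrt\rho-\sqrt{\rho'})^2\,\mathsf k(x,x')$. As $(\sqrt\rho-\sqrt{\rho'})^2\le|x-x'|$, Schur's test bounds it by $C\hbar\|\tilde f_\hbar\|^2$. This proves \eqref{upper}.

\emph{Step 4: An uncertainty principle.} For every $\Lambda>0$ there is $C_\Lambda$ such that all $z\in L^2(\R)$ supported in $[0,\infty)$ satisfy
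\[
\int_0^\Lambda|z|^2\le\tfrac12\|z\|^2+C_\Lambda\int_{|\xi_2|\ge4R}|\hat z|^2 .
\]
Otherwise a normalised sequence of counterexamples would have a subsequence converging in $L^2_{\rm loc}$ to a non-zero band-limited function that vanishes on a half-line. This is impossible, as band-limited functions are entire.

Apply the inequality to $f_\hbar(y,\hbar\,\cdot)$ and integrate over $y$. The high frequency part is negligible by Step 2, so
\[
\|f_\hbar\|^2\le\tfrac12\|f_\hbar\|^2+C_\Lambda\hbar^{2s+4}\N^2+(\Lambda\hbar)^{-1}(\rho f_\hbar,f_\hbar).
\]
Together with \eqref{upper} this gives
\begin{equation}\label{gain}
\|f_\hbar\|\le C\Lambda^{-1/2}\|\tilde f_\hbar\|+C_\Lambda\hbar^{s+1}\N,\qquad C\text{ independent of }\Lambda .
\end{equation}

\emph{Step 5: Summation.} For $j\ge0$, let $d_j$ be the $L^2$ norm of the part of $f$ with frequencies in $\{2^j\le|\xi_1|<2^{j+1},\ |\xi_2|\le R|\xi_1|\}$. Then $d_j\le C2^{-jr}\N$. Taking $\hbar=2^{-j}$ in \eqref{gain} we get, with a fixed $J$,
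\[
d_j\le C\Lambda^{-1/2}\sum_{|i-j|\le J}d_i+C_\Lambda2^{-j(s+1)}\N .
\]
Let $\omega_j=2^{jr+(s+1-r)\min(j,j_0)}$. Then $\sup_j\omega_jd_j$ is finite, and $\omega_j/\omega_i$ is bounded for $|i-j|\le J$, uniformly in $j_0$. Fixing $\Lambda$ large, we can absorb the sum and obtain $\sup_j\omega_jd_j\le C\N$. Letting $j_0\to\infty$ gives $d_j\le C2^{-j(s+1)}\N$. Together with (a), this proves the lemma.
\end{proof}

\subsection{The linearised equation}

\begin{lemma}\label{apriori}
Assume \eqref{H}. Let $\A(t)$, $0\le t\le1$, be a continuous path of pairs, and put $T_t=\Pi_0(X-\A(t)^*)$. If $u=\Pi_{-1}u$ is a distribution supported over $M$ and $T_tu\in H^{s+3}$, then $u\in H^s$ and $\|u\|_s\le C_s\|T_tu\|_{s+3}$, with $C_s$ independent of $u$ and $t$.
\end{lemma}

\begin{proof}
Write $q=T_tu$. As $\A$ is a pair, $(X-\A^*)u=q+f$ with $f=e^{-2i\theta}(f'+e^{i\theta}f'')$, where $f',f''$ are distributions supported in $M$. Let $R$ be a smooth invertible solution of $(X-\A^*)R=0$ on $SM_1$, continuous in $t$. Then $X(R^{-1}u)=R^{-1}(q+f)$, so $R^{-1}f$ and $-R^{-1}q$ have the same integrals over geodesics. The integrals of $R^{-1}f$ over a geodesic and over its reverse are the two components of $I_W(f',f'')$, where
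\[
W(x,v)=e^{-2i\theta}\begin{pmatrix}R(x,v)^{-1}&0\\0&R(x,-v)^{-1}\end{pmatrix}\begin{pmatrix}1&e^{i\theta}\\1&-e^{i\theta}\end{pmatrix}.
\]
This weight is invertible, and $\|I_W(f',f'')\|_{s+3}\le C\|q\|_{s+3}$. By Lemma \ref{reg}, $f\in H^s$. Integrating along the flow shows that $u\in H^s$ with $\|u\|_s\le C\|q+f\|_s$. Using Lemma \ref{reg} again with $r=s-2$, we get
\[
\|u\|_s\le C(\|T_tu\|_{s+3}+\|u\|_{s-1}).
\]
If the last term could not be dropped, there would be $t_j\to t$ and $u_j$ with $\|u_j\|_s=1$ and $\|T_{t_j}u_j\|_{s+3}\to0$. A subsequence would converge in $H^{s-1}$ to some $u\ne0$ with $T_tu=0$. This contradicts Corollary \ref{support}, because $M_1$ has a strictly convex function.
\end{proof}

\begin{lemma}\label{solve}
Assume \eqref{H}. For continuous paths $\A(t)$ in $\mho$ and $f(t)$ in $\Omega_{\ge-1}(M)$ there is a continuous path $H(t)$ in $\Omega_{\ge0}(M)$ with $(X+\A(t))H(t)=f(t)$.
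\end{lemma}

\begin{proof}
By Lemma \ref{fac} we may assume that the $\A(t)$ are pairs. Put $L=X+\A(t)$ and fix an integer $k\ge0$. Suppose that $u$ is in the dual of $\Omega_{\ge-1}$ and $|(u,LH)|\le\|H\|_k$ for all $H\in\Omega_{\ge0}$. Then $\|T_tu\|_{-k}\le C$, so Lemma \ref{apriori} gives $|(u,f)|\le C_k\|f\|_{k+3}$ for all $f\in\Omega_{\ge-1}$. By the Hahn-Banach theorem, every such $f$ lies in the $C^\infty$-closure of $L\{H:\|H\|_k\le C_k\|f\|_{k+3}\}$.

The constant $C_k\geq1$ is independent of $t$. Using a partition of unity in $t$, for any continuous path $f^k$ we thus find a continuous path $H^k$ such that $f^{k+1}:=f^k-LH^k$ satisfies
\[
\sup_t\|H^k\|_k\le C_k\sup_t\|f^k\|_{k+3},\qquad\sup_t\|f^{k+1}\|_{k+4}\le2^{-k}/C_{k+1}.
\]
Start with $f^0=f$ and iterate. The series $H=\sum_kH^k$ converges in every Sobolev norm, uniformly in $t$, and $LH=f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
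Apply Lemma \ref{solve} to the attenuation $[\A(t),\cdot\,]$ on $\C^{n\times n}$. We get a continuous path $H(t)$ in $\Omega_{\ge0}$ with
\begin{equation}\label{lin}
XH+[\A,H]=-\dot\A .
\end{equation}
Solve $\dot F=HF$ with $F(0)=\Id$. The Picard series for $F$ and $F^{-1}$ converge in $\Omega_{\ge0}$, so $F(t)\in\G$. The error $E=(X+\A)F$ satisfies
\begin{equation}\label{error}
\dot E=HE+(XH+[\A,H]+\dot\A)F,\qquad E(0)=0 .
\end{equation}
By \eqref{lin}, $E\equiv0$.
\end{proof}

\subsection{Obstructions}\label{s_obs}
We now drop \eqref{H} and prove the two `only if' statements.

\begin{proposition}
If $\mho_0$ is dense in $\mho$, then $M$ is non-trapping. If $\mho_0=\mho$, then \eqref{H} holds.
\end{proposition}

\begin{proof}
The attenuations with $\re\tr\A>0$ on $SM$ form a non-empty open set. If one of them has an integrating factor $F$, then $X\log|\det F|=-\re\tr\A\le-c<0$. As $\log|\det F|$ is bounded, $M$ is non-trapping.

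Now let $\mho_0=\mho$. Then $M$ is a disk. Given a scalar $f\in\Omega_{\ge-1}$, let $F\in\G$ be an integrating factor for $\mathrm{diag}(f,0,\dots,0)$. The fibrewise holomorphic extension of $\det F$ to the contractible space $Z$ has no zeros. So $w=-\log\det F$ lies in $\Omega_{\ge0}$, and $Xw=f$. By the open mapping theorem there is an $m$ such that a solution can always be chosen with $\|w\|\le C\|f\|_m$. Summing a series, we see that $Xw=f$ has a solution $w\in\Pi_0L^2$ for every $f\in\Pi_{-1}H^m$.

We use two facts, both of which follow by taking the Fourier transform in $(x,\theta)$. If $w=\Pi_0w$, then $\WF(w)\subset\{\xi(V)\ge0\}$. If $\WF(f)\subset\{\xi(V)>0\}$, then $f-\Pi_{-1}f$ is smooth.

Suppose that there are conjugate points in the interior. Then some geodesic in $M^\circ$ has a scalar Jacobi field $y$ that is positive on an interval $(0,L)$ and negative just outside $[0,L]$. Its orbit in $SM$ is not periodic. So a neighbourhood of the orbit segment has coordinates $(t,z)\in(-\epsilon,L+\epsilon)\times\R^2$, with $X=\partial_t$ and the orbit given by $z=0$. For $\zeta\in\R^2$, the structure equations show that $(\zeta\cdot dz)(V)$ solves the Jacobi equation along the orbit, and every solution arises in this way. Choose $\zeta$ so that it equals $y$.

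Let $b\in H^m(\R^2)$ have compact support, with $\WF(b)$ equal to the ray through $(0,\zeta)$ (cf.\ \cite[Theorem 8.1.4]{Hor}). Let $\chi\in C_c^\infty((0,L))$ have integral $1$, and put $f=\chi(t)b(z)$. Then $\WF(f)\subset\{\xi(V)>0\}$, so there is $w=\Pi_0w$ with $Xw-f$ smooth. Modulo smooth functions, $w=w_-(z)$ for $t<0$ and $w=w_-(z)+b(z)$ for $t>L$, for some distribution $w_-$. Since $y<0$ in both regions, $(0,\zeta)$ lies neither in $\WF(w_-)$ nor in $\WF(w_-+b)$. This contradicts the choice of $b$.
\end{proof}

\section{Approximate integrating factors}

It remains to prove that $\mho_0$ is dense when $M$ is non-trapping. We use the preceding section only for simple surfaces. Say that a surface has property (D) if the liftable paths are dense among all $C^1$ paths in $\mho$ that start at $0$. Simple surfaces have (D) by Proposition \ref{lift}, and the next proposition lets us enlarge a surface without losing it.

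\begin{proposition}\label{bump}
Let $M'\subset M''$ be smoothly bounded compact subsets of $M_1^\circ$, where $M'=\{\phi\le c\}$ for a strictly convex function $\phi$ on $M_1^\circ$. Suppose that the closure of $M''\setminus M'$ lies in the interior of a simple disk $B\subset M_1^\circ$. If $M'$ has {\rm(D)}, then so does $M''$.
\end{proposition}

Put $D=B\cap M'$. The proof uses a Runge theorem for holomorphic functions on twistor space.

\begin{lemma}\label{runge}
Let $a\in\Omega_{\ge0}(B)$, and suppose that $Xa$ vanishes to infinite order on $SD$. Then there are $a^j\in\Omega_{\ge0}(B)$ with $Xa^j=0$ on $SB$ and $a^j\to a$ uniformly on $SD$ with all derivatives.
\end{lemma}

\begin{proof}
By the Hahn-Banach theorem it suffices to show that $(u,a)=0$ whenever $u=\Pi_0u$ is supported over $D$ and annihilates $\Omega_{\ge0}(B)\cap\ker X$. The map $X:\Omega_{\ge0}(B)\to\Omega_{\ge-1}(B)$ is onto by Lemma \ref{solve}, hence open. So $u=\Pi_0Xz$ for some $z=\Pi_{-1}z$ supported over $B$. By Corollary \ref{support}, $z$ is supported over $D$. Therefore $(u,a)=-(z,Xa)=0$, by \cite[Theorem 2.3.3]{Hor}.
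\end{proof}

\begin{proof}[Proof of Proposition \ref{bump}]
Let $\A(t)$ be a path over $M''$, extended to $M_1$. Approximate it over $M'$ by a liftable path, and extend the difference with a continuous extension operator. After this arbitrarily small change, $\A$ has a lift $F$ over $M'$. By Proposition \ref{lift} it also has a lift $G$ over $B$. By \eqref{error}, $H=\dot FF^{-1}$ and $H'=\dot GG^{-1}$ solve \eqref{lin} over $M'$ and $B$, respectively.

Extend $H$ to a continuous path in $\Omega_{\ge0}(M_1)$, and put $a=G^{-1}(H-H')G$ over $B$. For any matrix function $Y$ we have
\[
X(G^{-1}YG)=G^{-1}(XY+[\A,Y])G,
\]
so $Xa$ vanishes to infinite order on $SD$. Lemma \ref{runge} and a partition of unity in $t$ give continuous paths $a^j(t)$ in $\Omega_{\ge0}(B)\cap\ker X$ that converge to $a(t)$ on $SD$ with all derivatives, uniformly in $t$. Let $\chi\in C_c^\infty(B^\circ)$ equal $1$ near the closure of $M''\setminus M'$, and define over $M''$
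\[
H^j=(1-\chi)H+\chi\,(H'+Ga^jG^{-1}).
\]
Solve $\dot F^j=H^jF^j$ with $F^j(0)=\Id$. The path $\A^j=-(XF^j)(F^j)^{-1}$ is liftable over $M''$.

Over $M'$ we have $H^j\to H$, hence $F^j\to F$ and $\A^j\to\A$ as $C^1$ paths of smooth functions. Over $M''\setminus M'$ the $H^j$ may be unbounded in $j$, but they solve \eqref{lin} exactly. Since \eqref{error} is an ODE at each point of $SM''$, it follows that $\A^j=\A$ there. Thus $\A^j\to\A$ over all of $M''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $M$ be non-trapping, and take a strictly convex function on $M_1$. If $d$ is the distance to $\partial M_1$, then $d^2-d$ is strictly convex near $\partial M_1$. Add a convex increasing function of $d^2-d$ that is supported in a thin collar and blows up at $\partial M_1$. This gives a strictly convex exhaustion function $\phi$ on $M_1^\circ$.

Choose $\min\phi<c_0<c_1$ such that $\{\phi\le c_0\}$ is simple and $M\subset\{\phi\le c_1\}$. Take smooth functions $\chi_1,\dots,\chi_l\ge0$, each supported in the interior of a simple disk in $M_1^\circ$, with $\sum\chi_i\le1$ and with equality on $\{\phi\le c_1\}$. For small $\delta>0$, all functions $\phi_j=\phi-\delta\sum_{i\le j}\chi_i$ are strictly convex. If $c_0\le c\le c_1-\delta$, the sets $\{\phi_j\le c\}$, $0\le j\le l$, increase from $\{\phi\le c\}$ to $\{\phi\le c+\delta\}$. They are smoothly bounded, since the only critical point of $\phi_j$ is its minimum. Proposition \ref{bump} applies to any two consecutive ones.

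After finitely many steps we find that $\{\phi\le c_1\}$ has (D). Given $\A\in\mho$ over $M$, extend it to this set and approximate $t\A$ by liftable paths. Their values at $t=1$, restricted to $SM$, lie in $\mho_0$ and converge to $\A$.
\end{proof}

\section{Injectivity of X-ray transforms}

The two remaining theorems use only the results of \S\ref{s_ucp} and a standard regularity statement.

\begin{proof}[Proof of Theorem \ref{inj}]
If $I_\A f=0$, then $(X+\A)u=f$ has a solution with $u|_{\partial SM}=0$. On a non-trapping surface with strictly convex boundary this solution is smooth \cite[Proposition 5.2]{PSU12}. Extend $\A$ to a pair on $M_1$, and extend $u$ and $f$ by zero. The equation persists in the sense of distributions. Since $\A$ has degree $\le1$,
\[
\Pi_{m+1}(X+\A)\Pi_mu=\Pi_{m+1}f=0 .
\]
The surface $M_1$ has a strictly convex function, so Corollary \ref{support}, applied with the attenuation $-\A^*$, gives $\Pi_mu=0$. The same argument for $\bar u$ gives $u_k=0$ for $k\le-m$. This proves (i).

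For (ii) we use the pseudolinearisation of \cite{PSU12}. Let $R_\A$ and $R_\B$ be the solutions defining $C_\A$ and $C_\B$, and put $\varphi=R_\A R_\B^{-1}$. Then $u=\varphi-\Id$ vanishes on $\partial SM$ and solves
\[
Xu+\A u-u\B=\B-\A .
\]
The map $u\mapsto\A u-u\B$ is a pair on $\C^{n\times n}$, and the right hand side has degree $\le1$. By (i), $\varphi$ is smooth and of degree $0$. The equation then reads $\B=\A\triangleleft\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Extend the surface past $p$, and extend $f$ by zero. Choose a simple disk $B$ centred at $p$ and a strictly convex function $\phi$ with $d\phi(p)\neq0$ and $B\cap M=\{\phi\le0\}\subset O$. For small $\delta>0$, the function $\phi'=\phi-\delta\,d(p,\cdot)^2$ is strictly convex too. Put $D=B\cap M\cap\{\phi'\le-\epsilon\}$, where $\epsilon>0$ is so small that $M\cap\partial B\subset D$. The set $D$ is compact, does not contain $p$, and meets each geodesic of $B$ in an interval.

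For $x\in B^\circ\setminus D$, at least one of the two half-orbits of $(x,v)$ in $SB$ misses $SD$. Define
\[
u=\int_{t<0}f\circ\varphi_t\,dt\qquad\text{or}\qquad u=-\int_{t>0}f\circ\varphi_t\,dt,
\]
according to whether the backward or the forward half-orbit does. Both conditions are open. If both hold, the geodesic either misses $M$ or meets it in a segment in $O$ with endpoints on $\partial M$, so the definitions agree. Thus $u$ is bounded and $Xu=f$ over $B^\circ\setminus D$. Moreover $u=0$ over $\{\phi>0\}$, because there one of the half-orbits misses $M$.

Now $\Pi_1X\Pi_0u=\Pi_1f=0$, and likewise for $\bar u$. By Theorem \ref{ucp}, both $\Pi_0u$ and $\Pi_0\bar u$ vanish over a neighbourhood of $p$. Hence so do $u$ and $f=Xu$.
\end{proof}

\end{document}
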